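\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathcal{T}}
\newcommand{\va}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\title{Non-convergence of the Godunov scheme for systems of conservation laws with a linearly degenerate field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Godunov scheme does not converge, in general, for strictly hyperbolic systems in one space dimension with data of small total variation. This is proved for an explicit $3\times3$ system with an analytic flux, a genuinely nonlinear field, two linearly degenerate fields, and a strictly convex entropy near each state. For all but countably many mesh ratios allowed by the CFL condition, and for almost every shock, however weak, the approximations are uniformly bounded, no subsequence converges strongly, and no weak limit is a weak solution. The data can be smooth. One of the degenerate fields has zero speed, as in Lagrangian gas dynamics. Its Riemann invariant is controlled by the fractional variation of the nonlinear component along the grid lines. The increment it receives from a shock depends on the position of the shock in the grid, and the resulting oscillation is never damped.
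\end{abstract}

\tableofcontents

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{cl}
\p_tU+\p_xF(U)=0,\qquad U(0,\cdot)=U_0,\qquad (t,x)\in\R^+\times\R,
\end{equation}
where $F$ is smooth, $DF$ has real distinct eigenvalues, and each field is either genuinely nonlinear or linearly degenerate. Fix a mesh ratio $\nu>0$, a space step $h$ and the time step $\nu h$. The Godunov scheme \cite{God} starts from the averages $U_j^0$ of $U_0$ on the cells $[(j-1)h,jh)$ and sets
\begin{equation}\label{god}
U_j^{n+1}=U_j^n-\nu\big(F^n_{j+1/2}-F^n_{j-1/2}\big).
\end{equation}
Here $F^n_{j+1/2}$ is the flux at $x=0$ of the solution of the Riemann problem with data $(U^n_j,U^n_{j+1})$. We write $U_h$ for the corresponding piecewise constant function of $(t,x)$. If $U_h$ is bounded and converges almost everywhere, its limit is a weak solution \cite{LW}. The question is whether it converges when $U_0$ has small total variation and the CFL condition holds.

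\paragraph{Examples} Convergence, at least along a subsequence, is known in the following cases.
\begin{itemize}
\item Scalar equations, for which the scheme is monotone \cite{CM}.
\item Systems whose shock and rarefaction curves are straight lines \cite{LT,BJ}. The total variation then remains bounded.
\item Genuinely nonlinear $2\times2$ systems when a uniform $L^\infty$ bound is available \cite{DiP}, and isentropic gas dynamics \cite{DCL}. The proofs use compensated compactness.
\end{itemize}

For general systems with small $BV$ data, the Glimm scheme \cite{Glimm}, the vanishing viscosity method \cite{BB} and the semidiscrete upwind scheme \cite{Bia} all converge. The question has remained open for \eqref{god}; see the survey \cite{Bre}. Oscillations behind numerical shocks have long been observed \cite{AR}. Serre \cite{Se1,Se2} showed that the discrete shock profiles of a system can depend very irregularly on the shock speed. The closest result to ours is due to Baiti, Bressan and Jenssen \cite{BBJ}. For a triangular $2\times 2$ system they proved that a shock whose speed is nearly rational in grid units can make the total variation of $U_h$ arbitrarily large. This rules out a proof by $BV$ bounds, but it does not rule out convergence, since the oscillations in their example are damped by the numerical viscosity. In two space dimensions there is numerical evidence against convergence \cite{Ell}. We know of no earlier proof of non-convergence in one dimension for small data.

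In this paper we answer the question in the negative. One of the uniform bounds in the proof follows the analysis by Haspot and Junca \cite{HJ} of $2\times2$ systems with a linearly degenerate field, which uses the fractional $BV$ spaces of \cite{BGJ}.

\begin{defi}
Let $0<s\le1$. For a function on $\R$, or for a finite sequence, we set
$$TV^su=\sup_{x_1<\dots<x_k}\ \sum_{i<k}|u(x_{i+1})-u(x_i)|^{1/s},\qquad TV=TV^1 .$$
\end{defi}

The idea of \cite{HJ} is to follow the Riemann invariant $z$ of the degenerate field along its own characteristics. There $z=z_0+\eta$, where $\eta$ is a sum of cubic increments, one for each shock crossed. The values of the other invariant met along a characteristic come in the same order as in the initial data. Therefore $\eta$ is bounded by the $TV^{1/3}$ variation of the data, with no need for a $BV$ bound on $z$. See \cite{BCGJ,Glass} for related results.

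We apply this decomposition to the scheme. When the degenerate field has zero speed, its characteristics are grid lines. The ordering argument still works, the increments are now quadratic, and $z$ is bounded in terms of $TV^{1/2}$. The compactness step of \cite{HJ}, however, has no discrete counterpart. The increment left in a cell by a numerical shock depends on the phase of the shock relative to the time steps. This phase changes from cell to cell, and the scheme has no viscosity in a field of zero speed. We compute the resulting oscillation and show that it does not vanish. A third equation, nonlinear in $z$, then turns it into an error in the weak limit. The use of a triangular system, and the dependence on the phase, are taken from \cite{Se1,BBJ}.

\section{Presentation of the results}

Let $I$ be a bounded open interval and let $f,g\in C^\infty(\bar I)$ satisfy $1\le f'\le2$ and $f''>0$. Let $Z$ be a primitive of $g'/f'$. For $U=(u,v,y)\in I\times\R^2$ we study
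\begin{equation}\label{sys}
\begin{cases}
\p_tu+\p_xf(u)=0,\\
\p_tv+\p_xg(u)=0,\\
\p_ty+3\,\p_x\big(y-(v-Z(u))^2\big)=0 .
\end{cases}
\end{equation}
The eigenvalues are $0<f'(u)<3$. The middle field is genuinely nonlinear and the other two are linearly degenerate. Near each state there is a strictly convex entropy (Section \ref{sec:RI}). The CFL condition reads $0<\nu\le1/3$ and is assumed throughout.

For $u_+<u_-$ in $I$, let $\mathcal D(u_-,u_+)$ be the set of data $U_0=(u_0,v_0,y_0)\in BV(\R)$ such that, for some $R_0\ge0$,
$$u_+\le u_0\le u_-,\qquad u_0(x)=u_\pm\quad\text{for }\pm x>R_0 .$$
This set contains Riemann data and $C^\infty$ data of total variation $u_--u_+$. We say that \emph{the scheme fails} for $(u_-,u_+)$ if, for every $U_0\in\mathcal D(u_-,u_+)$, as $h\to0$:
\begin{itemize}
\item $U_h$ is bounded in $L^\infty(\R^+\times\R)$;
\item no subsequence of $U_h$ converges in $L^1_{loc}$;
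\item no weak-$*$ limit point of $U_h$ is a weak solution of \eqref{sys}.
\end{itemize}

\begin{theorem}[Non-convergence]\label{thm1}
Let $I=(1,2)$ and $f(u)=u^2/2$.
\begin{enumerate}
\item[(a)] Let $g(u)=(u-1)e^u$ and $Z(u)=e^u$. For every $\nu\in(0,1/3]$ outside a countable set, the scheme fails for almost every pair $1<u_+<u_-<2$.
\item[(b)] There is $g\in C^\infty(\bar I)$ such that, for every $\nu\in(0,1/3]$ and every $\varepsilon>0$, the scheme fails for a set of positive measure of pairs with $|u_\pm-3/2|<\varepsilon$.
\end{enumerate}
\end{theorem}

This theorem follows from a description of $U_h$ valid for all $f$ and $g$. Set
$$\sigma=u_--u_+,\qquad \lambda=\frac{f(u_-)-f(u_+)}{\sigma},\qquad c=\nu\lambda,\qquad \kappa=\frac{g(u_-)-g(u_+)}{f(u_-)-f(u_+)} .$$
Thus $c\in(0,1)$ is the shock speed in cells per time step. In Section \ref{sec:layer} we construct a continuous profile $W$, tending exponentially fast to $u_\pm$ at $\pm\infty$, such that
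\begin{equation}\label{prof}
W(\xi-c)=W(\xi)-\nu\big(f(W(\xi))-f(W(\xi-1))\big).
\end{equation}
The function $\tilde g=g-g(u_+)-\kappa\,(f-f(u_+))$ vanishes at $u_\pm$. We define
\begin{equation}\label{Phi}
\Phi(\xi)=\sum_{m\in\Z}\tilde g\big(W(\xi-cm)\big),\qquad
D(\xi)=\nu\big(\Phi(\xi-1)-\Phi(\xi)\big),\qquad
V=\frac1c\int_0^cD^2\,d\xi .
\end{equation}
The functions $\Phi$ and $D$ are continuous and $c$-periodic, and $D$ has zero mean.

\begin{theorem}[Decomposition of the numerical solution]\label{thm2}
Let $U_0\in\mathcal D(u_-,u_+)$.
\begin{enumerate}
\item[(i)] $U_h$ is bounded uniformly in $h$. For each constant state $U_*$ there is $C=C(f,g,\nu,U_*)$ such that
$$\|U_h-U_*\|_{L^\infty}\le C\big(\|U_0-U_*\|_{L^\infty}+TVu_0\big)$$
whenever the quantity in parentheses is at most $1$.
\item[(ii)] There are $x_0\le R$ with the following property. Let
$$\mathcal B=\{t>0,\ R<x<x_0+\lambda t\},\qquad \mathcal A=\{t>0,\ x>\max(R,x_0+\lambda t)\}.$$
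As $h\to0$, uniformly for $(n\nu h,jh)$ in a compact subset of the indicated region,
\begin{align}
u_j^n&=u_-+o(1),& v_j^n&=v_j^0+\kappa\sigma+D(j-x_0/h)+o(1)&&\text{in }\mathcal B,\label{dec}\\
u_j^n&=u_++o(1),& v_j^n&=v_j^0+o(1)&&\text{in }\mathcal A.\label{decA}
\end{align}
If $R_0=0$, then $x_0=R=0$.
\item[(iii)] Assume that $c$ is irrational, and let $(\bar u,\bar v,\bar y)$ be a weak-$*$ limit point of $U_h$. Then $\|v_h-\bar v\|^2_{L^2(K)}\to V|K|$ for every compact $K\subset\mathcal B$, and
\begin{equation}\label{defect}
\p_t\bar y+3\,\p_x\big(\bar y-(\bar v-Z(\bar u))^2\big)=3V\,\p_x\mathbf 1_{\mathcal B}\qquad\text{in }\{t>0,\ x>R\}.
\end{equation}
In particular, the scheme fails if $\Phi$ is not constant.
\end{enumerate}
\end{theorem}

\begin{remark}
The first two equations of \eqref{sys} form a closed $2\times2$ system of the class studied in \cite{HJ}. Strong convergence already fails for it. The third equation is only needed to make the weak limit wrong.
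\end{remark}

\begin{remark}
For Riemann data with $u_+<u_-$ and $c$ irrational, the whole family $U_h$ converges weakly. The limits of $u_h$ and $v_h$ are the exact components. Solving the linear equation \eqref{limy} below shows that the limit of $y_h$ is
$$y_{\rm exact}+V\,\mathbf 1_{\{0<x<\lambda t\}}-\frac{\lambda V}{3-\lambda}\,\mathbf 1_{\{\lambda t<x<3t\}} .$$
So the error also reaches the region ahead of the shock.
\end{remark}

\begin{remark}\label{rem:size}
The error does not decrease with $h$, but it can be very small. For Lax's flux $f(u)=\nu^{-1}\log(1+e^u)$, which goes back to \cite{Lax} and is used in a similar form in \cite{BBJ}, and for $g(u)=u$, we find in Section \ref{sec:proof} that
\begin{equation}\label{explicit}
V=8\nu^2\sum_{k\ge1}\frac{\sin^4(\pi k/c)}{k^2\sinh^2\big(2\pi^2k/(c\sigma)\big)} .
\end{equation}
Here the scheme fails for every shock with $c$ irrational, by an amount exponentially small in $1/\sigma$.
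\end{remark}

\begin{remark}\label{rem:limits}
The zero eigenvalue is essential to our example. If the flux of $v$ is replaced by $av+g(u)$ with $0<a<1$, then $v_h$ converges in $L^1_{loc}$ for Riemann data with $u_+<u_-$ (see the end of Section \ref{sec:proof}). We do not decide the convergence of \eqref{god} for general systems whose eigenvalues stay away from zero, nor that of the Lax--Friedrichs scheme. Lagrangian gas dynamics has a degenerate field of zero speed, but it is not triangular and our theorems do not cover it.
\end{remark}

Section \ref{sec:TV} contains the $TV^s$ estimate along a grid line. In Section \ref{sec:layer} we write down the scheme and study its shock layer. The two theorems are proved in Section \ref{sec:proof}.

\section{Ordered values and $TV^s$ along a grid line}\label{sec:TV}

The next lemma is the discrete form of the estimate along characteristics in \cite{HJ}.

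\begin{lemma}\label{lem:TV}
Let $u_j^0$ be the cell averages of $u_0$. Assume that $u_j^{n+1}$ lies between $u_{j-1}^n$ and $u_j^n$ for all $j$ and $n$. Then, for every $j$ and every $0<s\le1$,
$$\sum_{n\ge0}|u_j^{n+1}-u_j^n|^{1/s}\le TV^su_0 .$$
\end{lemma}

\begin{proof}
Deleting a term of a finite sequence does not increase $TV^s$. Neither does inserting a value which lies between its two neighbours. Indeed, each sum in the definition of $TV^s$ is a convex function of the inserted value, so it does not decrease when that value is replaced by a suitable one of the two neighbours.

Fix $j$ and $n$. For $0\le m\le n$ consider the sequence
$$S_m=\big(u_j^0,\dots,u_j^m,\ u_{j-1}^m,\dots,u_{j-n+m}^m\big).$$
To obtain $S_{m+1}$ from $S_m$, insert $u_i^{m+1}$ between $u_i^m$ and $u_{i-1}^m$ for $j-n+m<i\le j$, and then delete the terms $u_i^m$ with $i<j$. Hence $TV^sS_n\le TV^sS_0$. The terms of $S_0$ are averages of $u_0$ over translates of one cell, so $TV^sS_0\le TV^su_0$ by Jensen's inequality. Since $S_n=(u_j^0,\dots,u_j^n)$, the lemma follows.
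\end{proof}

\section{The Godunov scheme and its shock layer}\label{sec:layer}

\subsection{Riemann invariants and the Riemann problem}\label{sec:RI}

Set $z=v-Z(u)$ and $r=y-z^2$. For smooth solutions, \eqref{sys} becomes
$$\p_tz=0,\qquad \p_tu+f'(u)\p_xu=0,\qquad \p_tr+3\p_xr=0 .$$
Thus $(z-z_*)^2+(u-u_*)^2+(r-r_*)^2$ is an entropy for any constants $z_*,u_*,r_*$. Its Hessian with respect to $U$ is positive definite at the state with these coordinates.

The Riemann problem is solved for any two states by treating the three equations in turn. The solution consists of a stationary contact, a shock or a rarefaction with speeds in $[1,2]$, and a contact of speed $3$. No wave has negative speed, and the flux is continuous across the stationary contact. So $F^n_{j+1/2}=F(U_j^n)$, and \eqref{god} is the upwind scheme
\begin{equation}\label{up}
U_j^{n+1}=U_j^n-\nu\big(F(U_j^n)-F(U_{j-1}^n)\big).
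\end{equation}
Its first component can be written
\begin{equation}\label{harten}
u_j^{n+1}=u_j^n-a_j^n(u_j^n-u_{j-1}^n),\qquad \nu\le a_j^n\le2\nu<1 .
\end{equation}
In particular $u_+\le u_j^n\le u_-$, and Lemma \ref{lem:TV} applies.

\subsection{The scheme for the potential}

Discrete shock profiles of monotone scalar schemes and their stability are classical \cite{Jen,Se2}. We need a statement that is uniform in $h$ for a fixed function $u_0$, so we give a complete proof. Put
$$\va(q)=\frac\nu\sigma\big(f(u_++\sigma q)-f(u_+)\big),\qquad 0\le q\le1 .$$
In the rest of this section we use only that $\va(0)=0$, $\va(1)=c$, $0<\va'<1$ and $\va''>0$.

Let $\mathcal X$ be the set of nonincreasing $1$-Lipschitz functions on $\R$. For $\psi\in\mathcal X$ define
$$\T\psi(\xi)=\psi(\xi+c)+\va\big(\psi(\xi+c-1)-\psi(\xi+c)\big).$$
If $\psi_1,\psi_2\in\mathcal X$ and $d=\psi_1-\psi_2$, the mean value theorem gives
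\begin{equation}\label{mean}
(\T\psi_1-\T\psi_2)(\xi)=(1-a)\,d(\xi+c)+a\,d(\xi+c-1)
\end{equation}
for some $a=a(\xi)\in(0,1)$. So $\T$ preserves order. It commutes with translations and with the addition of constants, and therefore maps $\mathcal X$ to itself. It also preserves convexity, because $\va$ is the supremum of its tangents and these have slopes in $(0,1)$.

For $q\in[0,1]$ and $K\in\R$, the affine functions
\begin{equation}\label{aff}
\ell^n(\xi)=K-q\xi+n\big(\va(q)-cq\big)
\end{equation}
satisfy $\T\ell^n=\ell^{n+1}$. We build supersolutions from them.

\begin{lemma}\label{lem:super}
Let $\gamma>0$ satisfy $\va''\ge\gamma\va'(1-\va')$ on $[0,1]$. Let $(\ell_k^n)$ be finitely many sequences of the form \eqref{aff}, and set $B^n=\gamma^{-1}\log\sum_k\exp(\gamma\ell_k^n)$. Then $B^n\in\mathcal X$ and $\T B^n\le B^{n+1}$. Equality holds if $\va''=\gamma\va'(1-\va')$.
\end{lemma}

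\begin{proof}
The derivative of $B^n$ is an average of the slopes $-q_k$, so $B^n\in\mathcal X$. Fix $\xi$, and let $\pi_k$ be the weights of sum $1$ proportional to $\exp(\gamma\ell_k^n(\xi+c))$. We have $\ell_k^{n+1}(\xi)=\ell_k^n(\xi+c)+\va(q_k)$. Hence
\begin{align*}
\T B^n(\xi)-B^n(\xi+c)&=\va\Big(\gamma^{-1}\log\sum_k\pi_ke^{\gamma q_k}\Big),\\
B^{n+1}(\xi)-B^n(\xi+c)&=\gamma^{-1}\log\sum_k\pi_ke^{\gamma\va(q_k)} .
\end{align*}
The claim is then Jensen's inequality for $\Theta(X)=\exp\big(\gamma\va(\gamma^{-1}\log X)\big)$ on $[1,e^\gamma]$. This function is convex, and affine in the case of equality, since
$$\Theta''=\frac{\Theta}{X^2}\Big(\frac{\va''}{\gamma}-\va'(1-\va')\Big).\qedhere$$
\end{proof}

\subsection{The discrete shock}

From now on $\gamma=4\min\va''$, which is allowed in Lemma \ref{lem:super}. Let
$$\psi_*(\xi)=\max(0,-\xi),\qquad B(\xi)=\gamma^{-1}\log(1+e^{-\gamma\xi}),$$
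so that $\psi_*\le B\le\psi_*+\gamma^{-1}e^{-\gamma|\xi|}$.

\begin{lemma}\label{lem:fixed}
There is a unique $\Psi\in\mathcal X$ with $\T\Psi=\Psi$ and $\Psi-\psi_*\to0$ at $\pm\infty$. It is convex, and
$$\psi_*\le\T^k\psi_*\le\Psi\le\T^kB\le B,\qquad \varepsilon_k:=\|\T^kB-\T^k\psi_*\|_{L^\infty}\to0 .$$
\end{lemma}

\begin{proof}
Let $d$ be the difference of two such fixed points. If $d$ has a positive maximum at $\xi$, then by \eqref{mean} the same maximum is attained at $\xi+c,\ \xi+2c,\dots$ This contradicts $d\to0$. Exchanging the two fixed points gives uniqueness.

The functions $0$ and $-\xi$ are fixed by $\T$, so $\T\psi_*\ge\psi_*$. Lemma \ref{lem:super} gives $\T B\le B$. Thus $\T^k\psi_*$ increases, $\T^kB$ decreases, and both stay between $\psi_*$ and $B$. They are $1$-Lipschitz and $B-\psi_*\to0$ at infinity, so they converge uniformly. Both limits are fixed points, hence they coincide. Convexity is inherited from $\psi_*$.
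\end{proof}

Set $Q(\xi)=\Psi(\xi-1)-\Psi(\xi)$ and $W=u_++\sigma Q$. The fixed point equation reads
\begin{equation}\label{fix}
\va(Q(\xi))=\Psi(\xi-c)-\Psi(\xi).
\end{equation}
Subtracting it from its translate by $1$ gives \eqref{prof}. The profile $W$ is Lipschitz, nonincreasing, and tends exponentially fast to $u_\pm$.

\begin{lemma}\label{lem:strict}
If $c$ is irrational, then $W$ is strictly decreasing.
\end{lemma}

\begin{proof}
By \eqref{prof}, $W(\xi)$ is a strictly increasing function of each of $W(\xi+c)$ and $W(\xi+c-1)$. So if $W$ is constant on an interval, it is constant on the translates of that interval by $c$ and by $c-1$. The numbers $kc+l(c-1)$ with $k,l\ge0$ integers are dense in $\R$. Hence $W$ would be constant, which is false.
\end{proof}

Now let $U_0\in\mathcal D(u_-,u_+)$. Define
$$\phi_0(x)=\frac1\sigma\int_x^\infty(u_0-u_+),\qquad \beta=\frac c2-\va\Big(\frac12\Big)>0,\qquad n_0=\Big\lceil\frac{3R_0}{\beta h}\Big\rceil .$$
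There is $x_0\in[-R_0,R_0]$ such that $\phi_0(x)=x_0-x$ for $x\le-R_0$. We write $\theta=x_0/h$.

\begin{prop}\label{prop:layer}
There are a constant $C$ and a function $\omega$ tending to $0$ at infinity, both independent of $h$, with the following property. For $n\ge n_0$, $j\in\Z$ and $\xi=j-\theta-cn$,
\begin{equation}\label{layer}
|u_j^n-W(\xi)|\le\omega(n-n_0),\qquad |u_j^n-u_\pm|\le Ce^{-\gamma|\xi|/2}\quad\text{if }\pm\xi\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\psi^0(\xi)=h^{-1}\phi_0(x_0+h\xi)$, which belongs to $\mathcal X$, and let $\psi^n=\T^n\psi^0$. By induction from \eqref{up},
\begin{equation}\label{pot}
u_j^n=u_++\sigma\big(\psi^n(\xi-1)-\psi^n(\xi)\big),\qquad \xi=j-\theta-cn .
\end{equation}
We have $-1\le\phi_0'\le0$, $\phi_0=0$ on $[R_0,\infty)$ and $\phi_0\le2R_0$ on $[-R_0,R_0]$. Therefore
$$\psi_*\le\psi^0\le\max\big(0,\,-\xi,\,3R_0/h-\xi/2\big).$$
Lemma \ref{lem:super}, with the slopes $q=0,\ 1,\ 1/2$, gives
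$$\psi_*\le\psi^n\le\gamma^{-1}\log\Big(1+e^{-\gamma\xi}+e^{\gamma(3R_0/h-\beta n-\xi/2)}\Big).$$
For $n\ge n_0$ this implies
\begin{equation}\label{sand}
\psi_*\le\psi^n\le B+\gamma^{-1}e^{-\gamma\beta(n-n_0)}e^{-\gamma|\xi|/2}.
\end{equation}
The second estimate in \eqref{layer} follows from \eqref{pot} and \eqref{sand}. If $n\ge n_0+2k$, apply $\T^k$ to \eqref{sand} at step $n-k$. By Lemma \ref{lem:fixed},
$$\|\psi^n-\Psi\|_{L^\infty}\le\varepsilon_k+\gamma^{-1}e^{-\gamma\beta k},$$
which gives the first estimate.
\end{proof}

\section{Uniform bounds and non-convergence}\label{sec:proof}

We prove Theorem \ref{thm2} and then Theorem \ref{thm1}. Write $z_j^n=v_j^n-Z(u_j^n)$, $r_j^n=y_j^n-(z_j^n)^2$ and $p_j^n=|u_j^n-u_{j-1}^n|$. All constants are independent of $h$.

\subsubsection*{Control of $\|z_h\|_{L^\infty}$}

Since $g'=Z'f'$, Taylor's formula and \eqref{up} give
\begin{align*}
v_j^{n+1}-v_j^n&=-\nu Z'(u_j^n)\big(f(u_j^n)-f(u_{j-1}^n)\big)+O\big((p_j^n)^2\big)\\
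&=Z(u_j^{n+1})-Z(u_j^n)+O\big((p_j^n)^2\big).
\end{align*}
By \eqref{harten}, $\nu p_j^n\le|u_j^{n+1}-u_j^n|$. Hence
\begin{equation}\label{incr}
|z_j^{n+1}-z_j^n|\le C(p_j^n)^2\le C'|u_j^{n+1}-u_j^n|^2 .
\end{equation}
Lemma \ref{lem:TV} with $s=1/2$ then yields the decomposition
\begin{equation}\label{zbound}
z_j^n=z_j^0+\eta_j^n,\qquad |\eta_j^n|\le\sum_{m\ge0}|z_j^{m+1}-z_j^m|\le C'\,TV^{1/2}u_0\le C'(TVu_0)^2 .
\end{equation}

\subsubsection*{Control of $\|r_h\|_{L^\infty}$}

With $b=3\nu\le1$, the third component of \eqref{up} reads
$$r_j^{n+1}=(1-b)r_j^n+b\,r_{j-1}^n-\big((z_j^{n+1})^2-(z_j^n)^2\big).$$
By \eqref{incr} and \eqref{zbound}, the last term is at most $L\nu p_j^n$ in absolute value, for some constant $L$. From \eqref{harten},
$$p_j^{n+1}\le(1-a_j^n)p_j^n+a_{j-1}^np_{j-1}^n .$$
So $P_j^n=\sum_{i>j}p_i^n$ satisfies
$$P_j^{n+1}\le P_j^n+2\nu p_j^n=(1-b)P_j^n+bP_{j-1}^n-\nu p_j^n .$$
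For any constant $r_*$, the quantity $X_j^n=|r_j^n-r_*|+LP_j^n$ therefore satisfies $X_j^{n+1}\le(1-b)X_j^n+bX_{j-1}^n$. It follows that
$$|r_j^n-r_*|\le\sup_i|r_i^0-r_*|+L\,TVu_0 .$$
Together with \eqref{zbound} and the maximum principle for $u$, this proves Theorem \ref{thm2}(i).

\subsubsection*{Decomposition of $v_h$}

We sum the second component of \eqref{up} over time, and use the first component to remove the multiple $\kappa f$ of the flux. This gives the exact formula
\begin{equation}\label{sum}
v_j^n=v_j^0+\kappa(u_j^n-u_j^0)+\nu\,(G_{j-1}^n-G_j^n),\qquad G_j^n=\sum_{m=0}^{n-1}\tilde g(u_j^m).
\end{equation}
Set $R=R_0+3R_0/\beta$. Consider indices with $jh\ge R+\delta$, where $\delta>0$ is fixed and $h$ is small.

The scheme propagates by one cell per step, so $u_j^m=u_+$ for $m\le n_0$. These terms do not contribute to $G_j^n$, and in particular $u_j^0=u_+$. For $m\ge n_0$, since $\tilde g(u_\pm)=0$, Proposition \ref{prop:layer} gives
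\begin{equation}\label{tail}
|\tilde g(u_j^m)|\le Ce^{-\gamma|j-\theta-cm|/2}.
\end{equation}
The same bound holds for $\tilde g(W(j-\theta-cm))$, for all $m\in\Z$.

Suppose that $(n\nu h,jh)$ stays in a compact subset of $\mathcal A$. Then $j-\theta-cn\to+\infty$ uniformly. So $u_j^n\to u_+$ and $G_j^n\to0$.

Suppose that it stays in a compact subset of $\mathcal B$. Then $j-\theta-cn\to-\infty$ uniformly. Fix $M>0$. Since $j-\theta\ge n_0-1+\delta/h$ and $c<1$, for small $h$ the indices $m$ with $|j-\theta-cm|\le M$ satisfy
$$n_0-1+\delta/h-M\le m<n .$$
In particular $n\ge n_0$, and $u_j^n\to u_-$ by \eqref{layer}. The number of these indices is bounded. For each of them $\tilde g(u_j^m)-\tilde g(W(j-\theta-cm))\to0$ uniformly, again by \eqref{layer}. By \eqref{tail}, the other indices contribute $O(e^{-\gamma M/2})$ to $G_j^n$ and to $\Phi(j-\theta)$. Letting $h\to0$ and then $M\to\infty$, we get
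$$G_j^n=\Phi(j-\theta)+o(1).$$

The same estimates hold with $j-1$ in place of $j$. Inserting them in \eqref{sum} proves Theorem \ref{thm2}(ii).

\subsubsection*{Failure of compactness}

Let $c$ be irrational. Let $D_h(x)=D(j-\theta)$ on the $j$-th cell. The integers are equidistributed modulo $c$, uniformly with respect to a shift. Hence
$$D_h\rightharpoonup0,\qquad D_h^2\rightharpoonup V\qquad\text{weakly-$*$ as }h\to0 .$$
The cell averages of $v_0$ converge to $v_0$ in $L^2_{loc}$. By \eqref{dec}, $\bar v=v_0+\kappa\sigma$ in $\mathcal B$, and $v_h-\bar v-D_h\to0$ in $L^2_{loc}(\mathcal B)$. This gives $\|v_h-\bar v\|^2_{L^2(K)}\to V|K|$.

In the region $\{x>R\}$, $u_h$ converges strongly, and so does $v_h$ outside $\mathcal B$. Thus, in that region,
$$z_h^2\rightharpoonup(\bar v-Z(\bar u))^2+V\mathbf 1_{\mathcal B}.$$
Multiply the third component of \eqref{up} by a test function, sum by parts, and pass to the limit. We obtain
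\begin{equation}\label{limy}
\p_t\bar y+3\p_x\bar y=3\p_x\Big((\bar v-Z(\bar u))^2+V\mathbf 1_{\mathcal B}\Big),
\end{equation}
which is \eqref{defect}.

If $V=0$, then $\Phi$ has the two incommensurable periods $1$ and $c$, so it is constant. Therefore $V>0$ when $\Phi$ is not constant. In that case the right-hand side of \eqref{defect} is a nonzero measure on the line $x=x_0+\lambda t$, and no weak limit point is a weak solution. Moreover no subsequence converges in $L^2(K)$ when $|K|>0$. By the uniform bound, none converges in $L^1_{loc}$. Theorem \ref{thm2} is proved.

\subsubsection*{Positivity of $V$ for the analytic flux}

We prove Theorem \ref{thm1}(a). Let $f(u)=u^2/2$ and $\alpha_\pm=\nu u_\pm$. Then
$$\va(q)=\alpha_+q+\tfrac12(\alpha_--\alpha_+)q^2,\qquad c=\tfrac12(\alpha_-+\alpha_+).$$
So $Q$ depends only on $\alpha=(\alpha_-,\alpha_+)$. It is defined for every $\alpha$ in
$$E=\{0<\alpha_+<\alpha_-<1,\ \ \alpha_-+\alpha_+\notin\mathbb Q\}.$$
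It is a measurable function of $\alpha$, being a pointwise limit of continuous ones.

Fix $\alpha\in E$. In the variable $a=\nu u$, the profile is $\hat W=\alpha_++(\alpha_--\alpha_+)Q$ and $g$ becomes $\hat g(a)=g(a/\nu)$. The number
$$\Lambda=\Phi(-1)-\Phi(0)$$
is a linear functional of $\hat g$ which depends only on $\alpha$. By the exponential decay of the profile it is bounded by $C\|\hat g'\|_{L^\infty}$. Hence there is a finite signed measure $\mu_\alpha$ on $[\alpha_+,\alpha_-]$ such that
$$\Lambda=\int\hat g'\,d\mu_\alpha\qquad\text{for all }\hat g\in C^1([\alpha_+,\alpha_-]).$$

This measure is not zero. Indeed, by Lemma \ref{lem:strict} and the irrationality of $c$, the values $\hat W(-cm)$ and $\hat W(-1-cm)$, $m\in\Z$, are all distinct. They accumulate only at $\alpha_\pm$. So there is a bump function $\hat g$ which equals $1$ at $\hat W(0)$ and vanishes at all the other values and at $\alpha_\pm$. For this function $\Lambda=-1$.

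For $g(u)=(u-1)e^u$ we have $g'(u)=ue^u$, so
$$\Lambda(\alpha,\nu)=\nu^{-2}\int a\,e^{a/\nu}\,d\mu_\alpha(a).$$
The integral is an entire function of $1/\nu$. It does not vanish identically. Otherwise all moments of $a\,d\mu_\alpha$ would vanish, and $\mu_\alpha$ would be zero because $\alpha_+>0$. Hence, for each $\alpha\in E$, the function $\Lambda(\alpha,\cdot)$ has finitely many zeros in each compact subset of $(0,\infty)$.

Let $E_\nu=\{\alpha\in E:\ \Lambda(\alpha,\nu)=0\}$. Suppose that $|E_\nu|>0$ for uncountably many $\nu$. Then there are $\delta>0$ and infinitely many distinct $\nu_i$ in a compact subset of $(0,\infty)$ with $|E_{\nu_i}|\ge\delta$. Since $|E|<\infty$, some $\alpha$ belongs to infinitely many $E_{\nu_i}$, a contradiction.

So $|E_\nu|=0$ for all $\nu$ outside a countable set. For such $\nu\le 1/3$ and almost every $(u_-,u_+)$, the speed $c$ is irrational and $\Phi$ is not constant. Theorem \ref{thm2}(iii) gives (a).

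\subsubsection*{Positivity of $V$ for every mesh ratio}

We prove Theorem \ref{thm1}(b), still with $f(u)=u^2/2$. By \eqref{fix} and the convexity of $\Psi$,
$$\va(Q(\xi-1))=\Psi(\xi-1-c)-\Psi(\xi-1)\ge c\,Q(\xi).$$
With $q=Q(\xi-1)$, and since $\lambda\le2$, this gives
$$Q(\xi)\le q-\frac{\sigma}{2\lambda}q(1-q)\le q-\frac\sigma4\,q(1-q).$$
Assume that $1/3\le Q(\xi)\le2/3$. If $q\le3/4$, then $q-Q(\xi)\ge3\sigma/64$. If $q>3/4$, then $q-Q(\xi)>1/12>3\sigma/64$. By \eqref{prof} and $f'\ge1$ we conclude that
\begin{equation}\label{step}
W(\xi-c)-W(\xi)\ge\frac{3\nu\sigma^2}{64}\qquad\text{whenever }\frac13\le Q(\xi)\le\frac23 .
\end{equation}

Let $\chi\ge0$ be smooth, nonzero and supported in $[0,1]$. For $k\ge2$ set $d_k=4^{-k}$, $m_k=3/2+3d_k$ and $J_k=[m_k,m_k+d_k^3]$. Define
$$g(u)=\sum_{k\ge2}e^{-1/d_k}\,\chi\Big(\frac{u-m_k}{d_k^3}\Big),$$
which is $C^\infty$. Fix $\nu$, and take a pair with $c$ irrational and $|u_\pm-(m_k\mp d_k)|<d_k/10$. The middle third of $[u_+,u_-]$ contains $J_k$, and $[u_+,u_-]$ meets no other $J_l$. In particular $\tilde g=g\ge0$ there.

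For $k$ large, \eqref{step} shows that the interval $W^{-1}(J_k)$ has length less than $c$. So $\Phi$ vanishes somewhere. It is not identically zero, because $W$ takes every value in $J_k$. Thus $\Phi$ is not constant, and Theorem \ref{thm2}(iii) gives (b). The proof of Theorem \ref{thm1} is complete.

\subsubsection*{Proof of Remarks \ref{rem:size} and \ref{rem:limits}}

Take $f(u)=\nu^{-1}\log(1+e^u)$ on an interval where $1\le f'\le2$. Then $\va''=\sigma\va'(1-\va')$. The equality case of Lemma \ref{lem:super} and the uniqueness in Lemma \ref{lem:fixed} give
$$\Psi(\xi)=\sigma^{-1}\log(1+e^{-\sigma\xi}).$$
The Fourier transform of $\Psi''$ at the frequency $\zeta$ is $(\pi\zeta/\sigma)/\sinh(\pi\zeta/\sigma)$. For $g(u)=u$, \eqref{fix} gives
$$\tilde g(W(\xi))=\sigma\Big(\Psi(\xi-1)-\Psi(\xi)-\frac{\Psi(\xi-c)-\Psi(\xi)}c\Big).$$
The $k$-th Fourier coefficient of $\Phi$ is $1/c$ times the transform of this function at $\zeta=2\pi k/c$. For $k\ne0$ its modulus is
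$$\frac{|\sin(\pi k/c)|}{|k|\sinh\big(2\pi^2|k|/(c\sigma)\big)} .$$
Parseval's identity for $D$ gives \eqref{explicit}.

Finally, let the flux of $v$ be $av+g(u)$ with $0<a<1$, and take Riemann data with $u_+<u_-$. Since $a<\lambda$, we can choose constants $\kappa_a$ and $g_0$ such that $g_a=g-g_0-\kappa_a(f-au)$ vanishes at $u_\pm$. Then $w=v-\kappa_au$ satisfies
$$w^{n+1}=Sw^n-\nu\,\Delta g_a(u^n),\qquad (\Delta w)_j=w_j-w_{j-1},\qquad S=\mathrm{Id}-\nu a\Delta .$$
By Proposition \ref{prop:layer}, with $n_0=0$, we have $\|g_a(u^n)\|_{\ell^1}\le C$. The kernel of $S^k$ is a binomial distribution, so $\|\Delta S^k\|_{\ell^1\to\ell^1}\le C(1+k)^{-1/2}$. Hence
$$h\,\|w^n-S^nw^0\|_{\ell^1}\le Ch\sqrt n,$$
which is $O(\sqrt h)$ on bounded time intervals. Since $S^nw^0$ and $u_h$ converge in $L^1_{loc}$, so does $v_h$.

\end{document}
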